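\documentclass{amsart}
\usepackage{amsthm,amssymb}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lmm}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\DeclareMathOperator{\df}{def}
\DeclareMathOperator{\ini}{in}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Art}{Art}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\Rps}{R^{\mathrm{ps}}}

\begin{document}

\title[Singularities of local Galois deformation rings]{Local Galois deformation rings, Frobenius splitting, and rational singularities}
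\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
B\"ockle, Iyengar and Pa\v{s}k\=unas proved that the framed deformation ring of an $n$-dimensional mod $p$ representation of the Galois group of a $p$-adic field is a complete intersection whose irreducible components are normal. We show that its singularities are much milder than this implies. For odd $p$, the special fiber of every component is strongly $F$-regular, with no restriction on the field, on $n$, or on the representation. For every $p$, the generic fiber has rational singularities. It follows that the generic fiber of the pseudodeformation ring has rational singularities, and so is Cohen--Macaulay.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Local Deformation Rings}
Let $F$ be an extension of $\Q_p$ of finite degree $d$, with absolute Galois group $G_F$. Let $L/\Q_p$ be a finite extension with ring of integers $\cO$, uniformizer $\varpi$ and residue field $k$. Following Mazur \cite{Ma}, one attaches to a continuous representation $\bar\rho\colon G_F\to\GL_n(k)$ the complete local $\cO$-algebra $R^\square$ which classifies its lifts. This ring is formally smooth when $H^2(G_F,\ad\bar\rho)=0$. In general it is defined by up to $n^2$ equations.

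Let $\mu$ be the group of roots of unity of $p$-power order in $F$, and let $\zeta$ generate it. We write $\delta\in R^\square$ for the value of the universal determinant at $\Art(\zeta)$, where $\Art$ is the reciprocity map. Assume that $L$ contains the roots of unity of order $|\mu|$. For a character $\chi\colon\mu\to\cO^\times$ put
$$R^\chi=R^\square/(\delta-\chi(\zeta)).$$
If $F$ has no nontrivial $p$-th root of unity, then $R^\chi=R^\square$.

Two-dimensional cases were described explicitly by B\"ockle \cite{Bo}. The general structure theorem is due to B\"ockle, Iyengar and Pa\v{s}k\=unas, and was extended to other reductive groups by Pa\v{s}k\=unas and Quast \cite{PQ}.

\begin{thm}[\cite{BIP}]\label{BIP}
The rings $R^\square$ and $R^\chi$ are complete intersections, flat over $\cO$ of relative dimension $n^2(1+d)$. The irreducible components of $\Spec R^\square$ are the $\Spec R^\chi$. The rings $R^\chi$ and $R^\chi/\varpi$ are normal domains.
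\end{thm}

A normal complete intersection can be very singular: an example is the cone over a smooth hypersurface of large degree. Theorem \ref{BIP} therefore leaves open whether deformation rings have rational singularities, and whether the corresponding property holds modulo $p$. We answer the first question for all $p$, and the second for all odd $p$.

\subsection{The Special Fiber}
An $F$-finite domain $R$ of characteristic $p$ is \emph{strongly $F$-regular} if, for every nonzero $\varphi\in R$, the $R$-linear map $R\to R^{1/q}$ sending $1$ to $\varphi^{1/q}$ splits for some power $q$ of $p$. (In such terms the letter $F$ stands for Frobenius.) For Gorenstein rings this is equivalent to $F$-rationality, the counterpart of rational singularities in characteristic $p$. Our main result is the following.

\begin{thm}\label{main}
Let $p$ be odd. For all $F$, $n$, $\bar\rho$ and $\chi$, the ring $R^\chi/\varpi$ is strongly $F$-regular.
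\end{thm}

Note that $R^\chi/\varpi$ is the reduced quotient of $R^\square/\varpi$. The prime $p$ may be small compared with $n$, and it may divide $n$. The work of Ma and Schwede \cite{MS} carries the theorem over to mixed characteristic:

\begin{cor}\label{splinter}
Let $p$ be odd. Then $R^\chi$ is pseudo-rational. It is also a splinter, that is, a direct summand of each of its module-finite extension rings.
\end{cor}

\subsection{The Generic Fiber and Pseudorepresentations}
After inverting $p$ we need no assumption on the prime.

\begin{thm}\label{generic}
For all $p$, $F$, $n$ and $\bar\rho$, the ring $R^\square[1/p]$ has rational singularities.
\end{thm}

Let $\Rps$ be the universal deformation ring of the pseudorepresentation of $\bar\rho$, in the sense of Chenevier \cite{Ch}. The closed points of $\Spec\Rps[1/p]$ classify semisimple $p$-adic representations whose reduction has the same semisimplification as $\bar\rho$. This scheme is normal by \cite{BIP}. We obtain:

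\begin{thm}\label{pseudo}
For all $p$, $F$, $n$ and $\bar\rho$, the ring $\Rps[1/p]$ has rational singularities. In particular it is Cohen--Macaulay.
\end{thm}

\subsection{Surface Groups and Sums of Commutators}
The closest earlier results concern fundamental groups of closed surfaces, which satisfy a duality similar to that of $G_F$. Aizenbud and Avni \cite{AA} proved that their representation varieties have rational singularities when the genus is large. Budur \cite{Bu} treated $\GL_n$ in every genus at least two, and Herbig, Schwarz and Seaton \cite{HSS} treated all semisimple groups. Vernet \cite{Ve} extended Budur's method to moment maps of totally negative quivers. From these papers we take the strategy of passing to the quadratic equations given by the cup product, and of degenerating them further.

Their results do not apply to $G_F$, for two reasons. They are proved in characteristic zero, and so say nothing about a given prime. Moreover, Tate duality involves the cyclotomic character, so the quadratic equations are in general not those of a moment map. We show that their essential part has the form
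\begin{equation}\label{comm}
A_{i+1}B_i-B_iA_i+C_{i+1}D_i-D_iC_i=0,
\end{equation}
where $i$ runs over successive Tate twists of an irreducible constituent. These equations are linear in the matrices $B_i$ and $D_i$. The main step is to find a maximal minor of this linear system whose initial form is a product of independent linear forms. Such a minor gives a Frobenius splitting in every characteristic. Here we use the criteria of Fedder \cite{Fe} and Glassbrenner \cite{Gl}. The use of squarefree initial terms is familiar from work such as \cite{Kn}.

\subsection{Further Discussion}
We do not prove Theorem \ref{main} for $p=2$. In that case the cup product need not be alternating, and for $F=\Q_2$ a character has only three independent self-extensions, whereas we use four. We also make no claim about $\Rps$ before inverting $p$.

It would be interesting to extend our results to the setting of \cite{PQ}. The analogue of \eqref{comm} is the equation $[A,B]+[C,D]=0$ in a graded reductive Lie algebra, with $A,C$ of degree $0$ and $B,D$ of degree $1$. Our minor is specific to $\GL_n$.

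\subsection{Plan}
In Section 2 we attach a number, the defect, to a system of equations in characteristic $p$, and show how it detects strong $F$-regularity. In Section 3 we compute it for the equations \eqref{comm}. In Section 4 we find these equations inside the cup product on Galois cohomology. Section 5 contains the proofs of Theorem \ref{main} and Corollary \ref{splinter}, and Section 6 those of Theorems \ref{generic} and \ref{pseudo}.

\section{Frobenius Splitting of Complete Intersections}

\subsection{Outline}
The tangent cone of a deformation ring is not always strongly $F$-regular, or even irreducible. We therefore measure the failure of this property by a number which can only increase under degeneration. After establishing its formal properties, we give two criteria for it to vanish.

\subsection{Definitions}
Let $k$ be a perfect field of characteristic $p$, and let $S$ be $k[x_1,\dots,x_N]$ or $k[[x_1,\dots,x_N]]$. Put $\fm=(x_1,\dots,x_N)$ and $\fm^{[q]}=(x_1^q,\dots,x_N^q)$, where $q$ runs over $p,p^2,\dots$. A \emph{system} is a sequence $f=(f_1,\dots,f_h)$ in $\fm$. In the polynomial case we require its members to be homogeneous.

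An $F$-finite ring is strongly $F$-regular if its local rings are. We use the following facts from \cite{HH1}, \cite{HH2}, \cite{Fe} and \cite{Gl}.
\begin{itemize}
\item[(F1)] Strongly $F$-regular local rings are normal domains. The strongly $F$-regular locus is open. The property is insensitive to completion, and it descends along faithfully flat maps.
\item[(F2)] If $R_\varphi$ is strongly $F$-regular and $1\mapsto\varphi^{1/q}$ splits for some $q$, then $R$ is strongly $F$-regular.
\item[(F3)] If $R$ is Gorenstein and local, and $R/t$ is strongly $F$-regular for a nonzerodivisor $t$ in the maximal ideal, then $R$ is strongly $F$-regular.
\item[(F4)] Let $f$ be a regular sequence with product $u$. For the ring $S_\fm/(f)$, the map $1\mapsto\varphi^{1/q}$ splits if and only if $\varphi u^{q-1}\notin\fm^{[q]}$.
\end{itemize}
By openness, a graded ring may be tested at $\fm$.

\begin{defn}
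For a system $f$ of length $h$ with product $u$, put
$$I_q(f)=(\fm^{[q]}:u^{q-1}),\qquad \fp(f)=\bigcap_q I_q(f).$$
The \emph{defect} of $f$ is $\df(f)=\hgt\fp(f)-h$. It is $\infty$ if $\fp(f)=S$.
\end{defn}

The ideal $\fp(f)$ contains $(f)$. It is the splitting prime of Aberbach and Enescu \cite{AE}.

\begin{lmm}\label{defect}
Let $f$ have finite defect, and let $R=S/(f)$. Then the ideals $I_q(f)$ decrease with $q$, the sequence $f$ is regular, and $R$ is reduced. Moreover, the following are equivalent:
\begin{enumerate}
\item $R$ is strongly $F$-regular;
\item $\df(f)=0$;
\item $R$ is normal and $\df(f)\le1$;
\item $R_\varphi$ is strongly $F$-regular for some $\varphi\notin\fp(f)$.
\end{enumerate}
\end{lmm}

\begin{proof}
Some $I_q$ is proper. Since $u^{q-1}$ is a multiple of $(u^{p-1})^{q/p}$, the ideal $I_p$ is proper. Flatness of Frobenius gives
$$(\fm^{[pq]}:u^{(p-1)q})=I_p^{[q]}\subset\fm^{[q]}.$$
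As $u^{pq-1}=u^{(p-1)q}u^{q-1}$, we get $I_{pq}\subset I_q$.

Let $P\subset\fm$ be a prime of height $c$ containing $f$. The ideal $P^{[p]}$ is $P$-primary, so localizing at $P$ shows that $P^{c(p-1)+1}\subset P^{[p]}\subset\fm^{[p]}$. But $u^{p-1}$ lies in $P^{h(p-1)}$ and not in $\fm^{[p]}$. Hence $c\ge h$, and $f$ is regular. By (F4) the Frobenius of $R$ splits, so $R$ is reduced.

If (1) holds, then $\fp(f)=(f)$ by (F4), which gives (2) and (3). If (2) or (3) holds, the ideal in $S$ of the singular locus of $R$ has larger height than $\fp(f)$, and this gives (4). Finally (4) implies (1) by (F4) and (F2).
\end{proof}

\subsection{The defect and degenerations}
For a power series, $\ini$ denotes the form of lowest degree. For a polynomial it denotes the part of lowest weight, with respect to given integer weights of the variables.

\begin{lmm}\label{degen}
\begin{enumerate}
\item We have $\df(f)\le\df(\ini f_1,\dots,\ini f_h)$.
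\item If $f,f'$ are polynomial systems of finite defect in disjoint sets of variables, then $\df(f,f')=\df(f)+\df(f')$.
\item If $f$ is a polynomial system and $U$ is a linear subspace, then $\df(f)\le\df(f|_U)$.
\end{enumerate}
\end{lmm}

\begin{proof}
The ideal $\fm^{[q]}$ is monomial. Hence $\varphi u^{q-1}\in\fm^{[q]}$ implies $\ini(\varphi)\ini(u)^{q-1}\in\fm^{[q]}$, and so $\ini\fp(f)\subset\fp(\ini f)$. Passing to the initial ideal preserves height, which proves (1).

Multiplication by $u^{q-1}$ embeds $S/I_q(f)$ in $S/\fm^{[q]}$. The tensor product of two such embeddings is injective, so $I_q(f,f')$ is generated by $I_q(f)$ and $I_q(f')$. In each degree the decreasing ideals $I_q$ stabilize. Therefore $\fp(f,f')$ is generated by $\fp(f)$ and $\fp(f')$, which proves (2). Taking $f'$ empty, we see that unused variables do not change the defect.

For (3) we may assume that $f|_U$ has finite defect, so that its members are nonzero. Choose coordinates so that $U$ is defined by the vanishing of some of them. Give these weight $1$ and the others weight $0$, and apply (1).
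\end{proof}

\subsection{Two criteria}

\begin{lmm}\label{tower}
Let $f$ be a polynomial system of defect $0$, let $v\notin(f)$ be a quadratic form, and let $y,z$ be new variables. Then $(f,yz-v)$ has defect $0$.
\end{lmm}

\begin{proof}
The coefficient of $(yz)^{q-1}$ in $v\,u^{q-1}(yz-v)^{q-1}$ is $vu^{q-1}$. Since $v\notin\fp(f)$, we get $v\notin\fp(f,yz-v)$. After inverting $v$, the new ring becomes $(S/(f))_v[y^{\pm1}]$, which is strongly $F$-regular. Apply Lemma \ref{defect}.
\end{proof}

\begin{prp}\label{crit}
Let $f=\mathbf M(x)\,y$ be a system of $h$ equations in $k[x,y]$ which is linear in the variables $y$. Let $\varphi\in k[x]$ be such that $(k[x,y]/(f))_\varphi$ is strongly $F$-regular, and let $g$ be an $h\times h$ minor of $\mathbf M$. Set some of the variables $x$ equal to zero and give weights to the others. Suppose that then
\begin{enumerate}
\item $\ini g$ is a nonzero constant times a product of independent linear forms, and
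\item $\ini\varphi$ is not in the ideal generated by these forms.
\end{enumerate}
Then $\df(f)=0$.
\end{prp}

\begin{proof}
Set to zero all variables $y$ except those, say $y_1,\dots,y_h$, which index the columns of $g$. Then
$$u^{q-1}\equiv g^{q-1}(y_1\cdots y_h)^{q-1}\pmod{y_1^q,\dots,y_h^q}.$$
This identity is well known (compare \cite{Gy}). It is enough to check it for invertible matrices, and $\GL_h$ acts on the socle of $k[y_1,\dots,y_h]/(y_1^q,\dots,y_h^q)$ by the character $\det^{q-1}$.

Extend the linear factors of $\ini g$ to a system of coordinates. By (2), some monomial of $\ini\varphi$ involves none of these factors. Hence $\ini(\varphi)\ini(g)^{q-1}\notin\fm^{[q]}$ for large $q$. It follows that $\varphi\notin\fp(f)$, and Lemma \ref{defect} applies.
\end{proof}

\section{Sums of Two Commutators}

\subsection{Outline}
Let $\Omega$ be a finite set of vertices arranged in an oriented chain or an oriented cycle. Cycles of length one are allowed. We write $\tau i$ for the successor of $i$, when it exists. To each vertex attach a space $V_i=k^{n_i}$ with $n_i\ge1$, and generic matrices $A_i,C_i\in\End(V_i)$. To each edge attach generic matrices $B_i,D_i\in\Hom(V_i,V_{\tau i})$. Put
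$$M_i=A_{\tau i}B_i-B_iA_i+C_{\tau i}D_i-D_iC_i.$$
In this section we prove two theorems, valid in every positive characteristic.

\begin{thm}\label{two}
The following systems have defect $0$.
\begin{itemize}
\item[(a)] For a chain: all entries of all $M_i$.
\item[(b)] For a cycle: all entries of all $M_i$, except the $(1,1)$ entry on one chosen edge.
\item[(c)] For a cycle of length one: the system in \textup{(b)} together with $\tr B$.
\end{itemize}
If the cycle in \textup{(b)} has length at least two, the omitted entry is not in the ideal generated by the others.
\end{thm}

\begin{thm}\label{lengthtwo}
For a cycle of length two, the system of all entries of both $M_i$ has defect at most $1$.
\end{thm}

Both are deduced from Proposition \ref{crit}, with $x=(A_i,C_i)$ and $y=(B_i,D_i)$. The defect of a polynomial system does not change when $k$ is enlarged, so we take $k$ algebraically closed.

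\subsection{A triangular minor}\label{minor}
Take every $A_i$ lower triangular and every $C_i$ upper triangular. Give their $(r,s)$ entries weight $(r-s)^2$. The variables $B_i,D_i$ occur only in $M_i$, so we can choose a minor for each edge separately.

Fix an edge. We drop the index $i$, and mark by a prime the objects at $\tau i$. Let $a_r,c_r,a'_r,c'_r$ be the diagonal entries of $A,C,A',C'$. For $1\le r\le n'$ and $1\le s\le n$ we have
$$M_{rs}=\sum_{j\le r}A'_{rj}B_{js}-\sum_{j\ge s}B_{rj}A_{js}+\sum_{j\ge r}C'_{rj}D_{js}-\sum_{j\le s}D_{rj}C_{js}.$$
Define the \emph{level} of $M_{rs}$ to be $\min(r,s)$, that of $B_{rs}$ to be $s$, and that of $D_{rs}$ to be $r$. The formula shows that an equation of level $m$ involves only variables of level at least $m$. Its terms of level exactly $m$ are
\begin{align*}
&\textstyle\sum_j(A'-a_m)_{rj}B_{jm}&&\text{in }M_{rm}\text{ for }r>m,\\
&\textstyle-\sum_jD_{mj}(C-c'_m)_{js}&&\text{in }M_{ms}\text{ for }s>m,
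\end{align*}
and the sum of these two expressions in $M_{mm}$.

For $1\le m\le\min(n,n')$ select the variables
$$B_{jm}\quad(1\le j\le n'-m+1),\qquad D_{mj}\quad(1\le j\le n-m).$$
The resulting square matrix is block triangular with respect to the level. Within level $m$, the equations $M_{ms}$ with $s>m$ involve only the variables $D_{mj}$. The minor is therefore
$$\pm\prod_m\det(A'-a_m)_{[m,n'],\,[1,n'-m+1]}\cdot\det(C-c'_m)_{[1,n-m],\,[m+1,n]},$$
where the subscripts indicate rows and columns.

In each of these determinants, the sum of the differences $r-s$ is the same for every term of the expansion. The sum of their squares is thus smallest for exactly one term, the one in which all the differences are equal. Hence the initial form of the minor is
\begin{equation}\label{initial}
\pm\prod_{r=1}^{n'}(a'_r-a_1)\cdot\prod_{m\ge2}\prod_jA'_{j+m-1,\,j}\cdot\prod_{m\ge1}\prod_jC_{j,\,j+m},
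\end{equation}
with $m\le\min(n,n')$ throughout.

We need three variants. Each changes only the block of level one.
\begin{itemize}
\item[(V1)] Omit the equation $M_{11}$ and the variable $B_{11}$. This removes the factor $a'_1-a_1$ from \eqref{initial}.
\item[(V2)] For a cycle of length one, replace $M_{11}$ by $\tr B$, to which we assign level one. Its only term of level one is $B_{11}$. Again the factor $a'_1-a_1$ is removed.
\item[(V3)] Keep all the equations, and select $D_{1n}$ instead of $B_{11}$. This replaces the factor $(a'_1-a_1)\prod_jC_{j,j+1}$ by $\prod_s(c_s-c'_1)$.
\end{itemize}

\subsection{Proof of Theorem \ref{two}}
Let $g$ be the product of the minors over all edges. On the chosen edge we use (V1) in case (b) and (V2) in case (c).

Every vertex is the head of at most one edge and the tail of at most one edge. So no off-diagonal variable occurs twice in $\ini g$. The remaining factors $a'_r-a_1$ are the edges of a graph whose vertices are the diagonal entries of the $A_i$. The only possible circuit in this graph consists of the factors $a'_1-a_1$ around a cycle $\Omega$, and one of these has been removed. Thus $\ini g$ is a product of independent linear forms. None of them involves a diagonal entry of any $C_i$.

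Suppose that $\Omega$ is not a cycle of length one. Let $\varphi$ be the product over all edges of the resultants of the characteristic polynomials of $C_i$ and $C_{\tau i}$. Where $\varphi\ne0$, the operators $D_i\mapsto C_{\tau i}D_i-D_iC_i$ are invertible, so the entries of $M_i$ may be used as coordinates in place of those of $D_i$. Our scheme is therefore smooth there, and the omitted entry does not vanish identically on it.

For a cycle of length one, let $\varphi$ be the discriminant of the characteristic polynomial of $C$. Since $\tr M=0$, our scheme is defined by $M=0$, together with $\tr B=0$ in case (c). In particular it is invariant under conjugation. Consider its fiber over a diagonal matrix $C$ with distinct eigenvalues. The off-diagonal equations determine the off-diagonal entries of $D$. The diagonal equations, for $2\le r\le n$, read
$$A_{r1}B_{1r}=B_{r1}A_{1r}-\sum_{j\ne1,r}(A_{rj}B_{jr}-B_{rj}A_{jr}).$$
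The right sides are nonzero, and involve neither the variables on the left sides nor the diagonal of $B$. By Lemma \ref{tower}, the fiber is a strongly $F$-regular complete intersection of the expected dimension. By (F3), our scheme is strongly $F$-regular where $\varphi\neq0$.

In both cases the restriction of $\varphi$ to upper triangular matrices is a nonzero polynomial in the diagonal entries of the $C_i$. Proposition \ref{crit} finishes the proof. \qed

\subsection{Proof of Theorem \ref{lengthtwo}}
Call the two spaces $V$ and $V'$, with $n\ge n'$. Let $B,D$ belong to the edge $V\to V'$, and $B',D'$ to the other edge.

If $n=n'=1$, the equations are $aB+cD$ and $aB'+cD'$ up to sign, where $a=A'-A$ and $c=C'-C$. Put $\Delta=BD'-B'D$. The identity in the proof of Proposition \ref{crit}, applied to the variables $a,c$, gives $u^{q-1}\equiv(ac\Delta)^{q-1}$ modulo $\fm^{[q]}$. The system $(a,c,\Delta)$ has defect $0$ by Lemma \ref{tower}. Hence $\fp=(a,c,\Delta)$, and our defect is $1$.

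Now let $n\ge2$. Form $g$ using (V3) on the edge $V\to V'$, and the unmodified minor on the other edge. As before, $\ini g$ is a product of independent linear forms. Let $\varphi$ be the minor of the operator $T\colon D\mapsto C'D-DC$ obtained by deleting the equation $(1,1)$ and the variable $D_{1n}$. For upper triangular $C,C'$ the operator is block triangular with respect to the rows of $D$. Therefore
$$\ini\varphi=\pm\prod_jC_{j,j+1}\cdot\prod_{r\ge2}\prod_s(c_s-c'_r).$$
No factor of this product lies in the prime ideal generated by the factors of $\ini g$. By Proposition \ref{crit} and (F3), it remains to show that the fibers over the pairs $(C,C')$ with $\varphi\ne0$ are strongly $F$-regular of the expected dimension.

For such a pair $T$ has corank at most one. The operator $D'\mapsto CD'-D'C'$ is the transpose of $-T$ under the trace pairing. If $T$ is invertible, the fiber is an affine space. Otherwise $C$ and $C'$ have a common eigenvalue, and the kernels of the two operators are spanned by maps of rank one, $u_2\colon V\to V'$ and $u_1\colon V'\to V$. The fiber is then the product of an affine space with the scheme
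$$\tr\big((u_1A'-Au_1)B\big)=\tr\big((u_2A-A'u_2)B'\big)=0.$$
Let $L_1$ and $L_2$ be the spaces of linear forms spanned by the entries of $u_1A'-Au_1$ and of $u_2A-A'u_2$. On setting $A'=0$ they become the spans of the entries of $Av$ and of $\psi A$, for a nonzero vector $v$ and a nonzero covector $\psi$. These spans have dimension $n\ge2$ and meet in a line.

We can therefore choose $l_1\in L_1\setminus L_2$ and $l_2\in L_2\setminus L_1$. The plane spanned by $l_1,l_2$ contains neither $L_1$ nor $L_2$, so we can choose $l'_j\in L_j$ outside it. After linear changes of the variables $B$ and $B'$, the product $l_1l_2$ is a maximal minor of the two equations. Their scheme is smooth where $l'_1l'_2\ne0$. By Proposition \ref{crit} they have defect $0$, as required. \qed

\section{The Cup Product on Galois Cohomology}

\subsection{Outline}
In this section $\kappa$ is either a finite field of odd characteristic $p$ or a finite extension of $\Q_p$. Let
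$$\rho=\bigoplus_{i\in I}\rho_i\otimes V_i,\qquad V_i=\kappa^{n_i},\quad n_i\ge1,$$
where the $\rho_i$ are pairwise nonisomorphic absolutely irreducible representations of $G_F$ over $\kappa$, of dimensions $m_i$. We recall how the cup product enters the deformation ring of $\rho$. We then find a subspace of $H^1(\ad\rho)$ on which it is given by the matrices $M_i$.

\subsection{The quadratic relations}\label{relations}
Let $S=\kappa[[H^1(\ad\rho)^*]]$ and $h=\dim H^2(\ad\rho)$. By obstruction theory \cite[\S1.6]{Ma}, the versal deformation ring of $\rho$ on $\kappa$-algebras is $S/(f_1,\dots,f_h)$, where $f_j\in\fm^2$ and the quadratic parts of the $f_j$ are the coordinates of
$$\Phi\colon H^1(\ad\rho)\to H^2(\ad\rho),\qquad\Phi(x)=x\cup x.$$
The framed deformation ring is a power series ring over $S/(f)$ in $n^2-\dim H^0(\ad\rho)$ variables. We are free to change the basis of $H^2(\ad\rho)$.

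Let $\omega\colon G_F\to\kappa^\times$ be the cyclotomic character. Write $j=\tau i$ if $\rho_j\cong\rho_i(1)$. This divides $I$ into chains and cycles, which we call \emph{orbits}. In characteristic zero $\omega$ has infinite order, so comparing determinants shows that every orbit is a chain.

Put $E_{ij}=H^1(\Hom(\rho_i,\rho_j))$. Tate's local duality and Euler characteristic formula \cite[Ch.~VII]{NSW} give the following facts.
\begin{itemize}
\item The space $H^2(\Hom(\rho_i,\rho_j))$ has dimension one if $j=\tau i$, and vanishes otherwise.
\item The cup product $E_{j,\tau i}\times E_{ij}\to H^2(\Hom(\rho_i,\rho_{\tau i}))$ is a perfect pairing.
\item For every representation $N$ we have $\dim H^1(N)\ge d\dim N+\dim H^0(N)$.
\end{itemize}
Thus an element $x\in H^1(\ad\rho)$ has components $x_{ij}\in E_{ij}\otimes\Hom(V_i,V_j)$, and $\Phi$ has one component for each edge $i\to\tau i$:
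\begin{equation}\label{mesh}
\Phi_i(x)=\sum_{j\in I}x_{j,\tau i}\cup x_{ij}\in\Hom(V_i,V_{\tau i}).
\end{equation}

\subsection{The subspace attached to an orbit}\label{subspace}
Let $\Omega$ be an orbit with $s$ vertices. We may take its representations to be $\sigma,\sigma(1),\dots,\sigma(s-1)$, all on one vector space of dimension $m$. If $\Omega$ is a cycle, choose an isomorphism $J\colon\sigma(s)\to\sigma$, so that
$$\sigma(\gamma)J\sigma(\gamma)^{-1}=\omega(\gamma)^sJ\qquad(\gamma\in G_F).$$
If $\omega^s=1$, or if $\Omega$ is a chain, take $J=1$. In every case $J^{p-1}$ is scalar by Schur's lemma, so $J$ is semisimple. Let $\fc\subset\ad\sigma$ be its centralizer. Then $\ad\sigma=\fc\oplus\fc^\perp$ as representations of $G_F$, and the trace form is nondegenerate on both summands. We have $\dim\fc\ge m$, and so
\begin{equation}\label{loops}
\dim H^1(\fc)\ge dm+1\ge2.
\end{equation}
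For each edge we identify $\Hom(\rho_i,\rho_{\tau i})$ with $\ad\sigma(1)$, using $J$ on the edge which closes a cycle. We identify its $H^2$ with $\kappa$ by $\inv\circ\tr$, where $\inv\colon H^2(\kappa(1))\to\kappa$ is the invariant map.

\begin{prp}\label{standard}
For each orbit $\Omega$ there is a subspace $U_\Omega\subset H^1(\ad\rho)$, with coordinates $(A_i,B_i,C_i,D_i)$ as in Section 3, on which $\Phi_i=M_i$ for every edge of $\Omega$.
\end{prp}

\begin{proof}
Suppose first that $\Omega$ is not a cycle of length one. By \eqref{loops} and duality there are $\alpha_1,\alpha_2\in H^1(\fc)$ and $\beta_1,\beta_2\in H^1(\fc(1))$ such that $\big(\inv\tr(\alpha_a\cup\beta_b)\big)$ is the identity matrix. Graded commutativity gives $\inv\tr(\beta_b\cup\alpha_a)=-\inv\tr(\alpha_a\cup\beta_b)$. Let $U_\Omega$ consist of the elements whose only nonzero components are
$$x_{ii}=\alpha_1\otimes A_i+\alpha_2\otimes C_i,\qquad x_{i,\tau i}=\beta_1\otimes B_i+\beta_2\otimes D_i\qquad(i\in\Omega).$$
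Then \eqref{mesh} gives $\Phi_i=M_i$. On the closing edge this uses the fact that $J$ commutes with $\fc$.

Now let $\Omega=\{i\}$ be a cycle of length one. The pairing on $E_{ii}$ is $b(x,y)=\inv\tr(J^{-1}x\cup y)$. It satisfies
\begin{equation}\label{skew}
b(y,x)=-b(JxJ^{-1},y).
\end{equation}
The summands $H^1(\fc)$ and $H^1(\fc^\perp)$ are orthogonal in both orders, and $b$ is symplectic on $H^1(\fc)$. If $m=1$, then $\omega=1$, so $F$ contains the $p$-th roots of unity and $d\ge p-1$. Hence in every case
\begin{equation}\label{dm}
dm\ge2.
\end{equation}
By \eqref{loops}, the symplectic space $H^1(\fc)$ has dimension at least four. Choose two orthogonal hyperbolic pairs $(\alpha_1,\beta_1)$ and $(\alpha_2,\beta_2)$ in it, and take
$$x_{ii}=\alpha_1\otimes A+\beta_1\otimes B+\alpha_2\otimes C+\beta_2\otimes D.$$
Then $\Phi_i=[A,B]+[C,D]$.
\end{proof}

\section{The Special Fiber}

\subsection{Outline}
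In this section $p$ is odd. The main work is the following case of Theorem \ref{main}.

\begin{thm}\label{semisimple}
If $\bar\rho$ is semisimple, then $R^\chi/\varpi$ is strongly $F$-regular.
\end{thm}

By (F1) we may enlarge $k$ whenever we wish, so we can use the notation of Section 4 with $\kappa=k$ and $\rho=\bar\rho$. Theorem \ref{two} accounts for all the quadratic relations except one on each cycle. We treat the missing relations by adding a few variables which occur only in $(1,1)$ entries. When $\omega=1$, one relation has to be replaced by $\delta-1$. At the end of the section we pass to arbitrary $\bar\rho$.

\subsection{Reduction to one orbit}
We write $e$ for the matrix unit in position $(1,1)$ in any of the spaces $\Hom(V_i,V_j)$. Fix a vertex $o\in I$, and let $\Omega_o$ be its orbit. For every cycle $\Omega\ne\Omega_o$ choose a vertex $i\in\Omega$, and put
$$W_\Omega=(E_{io}\otimes e)\oplus(E_{o,\tau i}\otimes e).$$
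The cup product is a nondegenerate hyperbolic quadratic form $Q_\Omega$ on $W_\Omega$, of rank at least $2dm_im_o$. We will restrict $\Phi$ to
$$U=\bigoplus_{\Omega}U_\Omega\ \oplus\bigoplus_{\text{cycles }\Omega\ne\Omega_o}W_\Omega\ \oplus\ W_o.$$
The space $W_o$ is chosen below. Its elements have nonzero components $x_{jj'}$ only for $j,j'\in\Omega_o$.

\begin{lmm}\label{others}
After a change of basis, the entries of the $\Phi_j|_U$ with $j\notin\Omega_o$ form a system of defect $0$. They do not involve the coordinates on $U_{\Omega_o}\oplus W_o$.
\end{lmm}

\begin{proof}
By \eqref{mesh}, we have $\Phi_i=M_i+Q_\Omega e$ at the chosen vertex of each cycle $\Omega\neq\Omega_o$, and $\Phi_j=M_j$ on all other edges outside $\Omega_o$. Different orbits involve disjoint sets of variables, so by Lemma \ref{degen} we may treat them separately.

For a chain use Theorem \ref{two}(a). For a cycle of length at least two, split off a hyperbolic plane from $Q_\Omega$. The $(1,1)$ entry of $\Phi_i$ takes the form $yz-v$, and $v$ is not in the ideal of the other entries by the last assertion of Theorem \ref{two}. So Theorem \ref{two}(b) and Lemma \ref{tower} apply.

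For a cycle of length one, replace the $(1,1)$ entry by $\tr\Phi_i=Q_\Omega$. This form has rank at least four by \eqref{dm}, so the same two results apply.
\end{proof}

By \eqref{mesh}, the spaces $W_\Omega$ contribute to the relations on $\Omega_o$ only if $\tau o=o$. In that case they contribute only to the $(1,1)$ entry of $\Phi_o$.

\subsection{Proof of Theorem \ref{semisimple} when $\omega\ne1$}
Here $\mu$ is trivial, so $R^\chi/\varpi$ is a power series ring over $S/(f)$. By Theorem \ref{BIP} the ring $S/(f)$ is normal. By Lemmas \ref{defect} and \ref{degen} and by (F3), it is enough to choose $W_o$ so that the coordinates of $\Phi|_U$, in some basis, have defect at most $1$.

\emph{Case 1: $\Omega_o$ is a chain.} Take $W_o=0$. The defect is $0$ by Theorem \ref{two}(a) and Lemma \ref{others}.

\emph{Case 2: $\Omega_o$ is a cycle of length $s\ge2$.} Suppose first that $\dim H^1(\fc)\ge3$. Extend the dual families $\alpha_1,\alpha_2$ and $\beta_1,\beta_2$ by classes $\alpha_3$ and $\beta_3$. Let $W_o$ consist of the elements with
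$$x_{\tau o,\tau o}=y\,\alpha_3\otimes e,\qquad x_{o,\tau o}=z\,\beta_3\otimes e.$$
If $\dim H^1(\fc)=2$, then $d=m=1$ by \eqref{loops}, and therefore $s=p-1$. For $p\ge5$, choose classes in $E_{\tau^2o,\tau o}$ and $E_{o,\tau^2o}$ with cup product $1$. Let $W_o$ be spanned by their tensor products with $e$, with coordinates $y,z$.

In both situations \eqref{mesh} gives $\Phi_o=M_o+yz\,e$, and $\Phi_j=M_j$ for the other $j\in\Omega_o$. The defect is $0$ by Theorem \ref{two}, Lemma \ref{tower} and Lemma \ref{others}.

There remains the situation $p=3$, $s=2$. Take $W_o=0$. The defect is at most $1$ by Theorem \ref{lengthtwo} and Lemma \ref{others}.

\emph{Case 3: $\Omega_o$ is a cycle of length one.} Since $\omega\ne1$, the matrix $J$ is not scalar, so $\dim H^1(\fc^\perp)\ge2$. Take $W_o=H^1(\fc^\perp)\otimes e$. By \eqref{skew}, the quadratic form $b(w,w)$ on $H^1(\fc^\perp)$ has polar form $b(w-JwJ^{-1},w')$, which is nondegenerate. After enlarging $k$ we may split off a hyperbolic plane from it.

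The entries of $\Phi_o$ other than $(1,1)$ are those of $M_o$. Together with the system of Lemma \ref{others} they form a system $\Psi$ of defect $0$. As the last relation take $\tr\Phi_o$. It has the form $yz-v$, where $y,z$ are coordinates on $W_o$ which occur neither in $v$ nor in $\Psi$. If $v\notin(\Psi)$, the defect is $0$ by Lemma \ref{tower}. Otherwise $v$ is a linear combination of the quadrics in $\Psi$, and a change of basis turns the last relation into $yz$. Since $\fp(yz)=(y,z)$, the defect is then $1$. \qed

\subsection{Proof of Theorem \ref{semisimple} when $\omega=1$}
Now every orbit is a cycle of length one, and $b(x,y)=\inv\tr(x\cup y)$ is a symplectic form on $H^1(\ad\rho)$. We have $\sum_i\tr\Phi_i(x)=b(x,x)=0$. Hence the coordinates of $\Phi$ are spanned by the following $h-1$ quadrics: the entries other than $(1,1)$ of all $\Phi_i$, and the traces of the $\Phi_i$ with $i\ne o$. Call this system $\Psi$, and let $f'$ be the corresponding relations in $S$. By Lemma \ref{others} and Theorem \ref{two}(b), applied with $W_o=0$, the system $\Psi|_U$ has defect $0$. Therefore $\Psi$ has defect $0$ as well.

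The determinant is invariant under conjugation, so $\delta$ comes from $S/(f)$. We lift it to $S$. It is enough to prove that
\begin{equation}\label{goal}
S/(f',\delta-1)\text{ is strongly $F$-regular of dimension }\dim S-h.
\end{equation}
Indeed, this ring is then a domain. Its quotient $S/(f,\delta-1)$ has the same dimension, by Theorem \ref{BIP} and the Euler characteristic formula. So the two rings are equal, and $R^\chi/\varpi$ is a power series ring over them.

By duality there is a class $\theta\in H^1(G_F,\mathbb F_p)$ such that $\psi(\Art\zeta)=\inv(\theta\cup\psi)$ for all $\psi\in H^1(G_F,\mathbb F_p)$. It is nonzero, because $\zeta$ is not a $p$-th power in $F$. The linear part of $\delta-1$ is
$$x\mapsto(\tr x)(\Art\zeta)=b(\theta\cdot1,x).$$

\emph{Case 1: the class $\theta\cdot1$ is nonzero in some $E_{ii}$.} Take this vertex as $o$, and take $W_o=0$. In the construction of $U_{\Omega_o}$ choose $\alpha_1=\theta\cdot1$. On $U$, the linear part of $\delta-1$ is $\tr B_o$ plus a linear form in the variables of the other vertices. Give weight $-1$ to the entries of $B_o$ and $D_o$, and weight $0$ to all other variables. The members of $\Psi|_U$ are homogeneous for these weights, and the initial part of the linear form is $\tr B_o$. By Theorem \ref{two}(c) and Lemmas \ref{others} and \ref{degen}, the system $(f',\delta-1)$ has defect $0$. This proves \eqref{goal}.

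\emph{Case 2: the class $\theta\cdot1$ vanishes in every $E_{ii}$.} Then there are matrices $N_i$ with
$$\rho_i(\gamma)N_i\rho_i(\gamma)^{-1}=N_i+\theta(\gamma)\qquad(\gamma\in G_F).$$
They are not scalar. They are semisimple, because $N_i^p-N_i$ is scalar by Schur's lemma. Put $N=\bigoplus N_i\otimes1$. The operator $\ad N$ on $\ad\rho$ commutes with $G_F$ and is skew for the trace form. So $b([N,x],y)$ is a symmetric bilinear form on $H^1(\ad\rho)$.

We have $\delta-1\in\fm^2$. Let $Q$ be its quadratic part, and put $Q_0(x)=\frac12b([N,x],x)$. We claim that $Q-Q_0$ is a linear combination of the members of $\Psi$. The ideal $(\Psi)$ is radical by Lemma \ref{defect}. It therefore suffices to show that $Q(x)=Q_0(x)$ for every class $x$ with $x\cup x=0$, defined over a finite extension $k'$ of $k$.

Such a class is tangent to a deformation over $k'[t]/t^3$, on which $\delta=1+Q(x)t^2$. Substituting $t=\epsilon+\eta$ gives a deformation $\rho'$ over $k'[\epsilon,\eta]/(\epsilon^2,\eta^2)$, with $\delta(\rho')=1+2Q(x)\epsilon\eta$. Represent $x$ by a cocycle so that $\rho'\bmod\epsilon$ is $\rho_\eta=(1+\eta x)\rho$. Then $\rho'=(1+\epsilon\tilde x)\rho_\eta$, where $\tilde x$ is a cocycle for $\ad\rho_\eta$ which lifts $x$. Since $\delta(\rho_\eta)=1$, we have
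$$\delta(\rho')=1+\epsilon\,(\tr\tilde x)(\Art\zeta)=1+\epsilon\,\inv\tr(\theta\cdot1\cup\tilde x).$$
On the other hand,
$$\rho_\eta(\gamma)N\rho_\eta(\gamma)^{-1}-N=\theta(\gamma)-\eta\,[N,x(\gamma)].$$
Thus $\theta\cdot1$ is cohomologous to $\eta[N,x]$ in $\ad\rho_\eta$. It follows that $\delta(\rho')=1+\epsilon\eta\,b([N,x],x)$, which proves the claim.

After subtracting a linear combination of the $f'$ from $\delta$, we may assume that $Q=Q_0$. Let $\mathfrak n_i\subset\ad\rho_i$ be the centralizer of $N_i$. It is a direct summand on which the trace form is nondegenerate. As in the proof of Proposition \ref{standard}, the space $H^1(\mathfrak n_i)$ is symplectic of dimension at least four. At each vertex choose $\alpha_1,\beta_1,\alpha_2,\beta_2$ in $H^1(\mathfrak n_i)$, and take $W_o=H^1(\mathfrak n_o^\perp)\otimes e$.

The system $\Psi|_U$ does not involve $W_o$, and has defect $0$. The space $W_o$ has dimension at least $2d\ge4$. The form $Q_0$ is nondegenerate on $W_o$, and $W_o$ is orthogonal to the other summands of $U$ with respect to $Q_0$. After enlarging $k$ we can therefore write $Q_0|_U=yz-v$, where $y,z$ are coordinates on $W_o$ not occurring in $v$, and $v|_{W_o}\ne0$. In particular $v\notin(\Psi|_U)$. By Lemmas \ref{tower} and \ref{degen}, the system $(f',\delta-1)$ has defect $0$. This proves \eqref{goal}. \qed

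\subsection{Arbitrary residual representations}\label{global}
We use the scheme of representations with fixed residual pseudorepresentation, constructed by Wang-Erickson \cite{WE} and studied in \cite[\S3]{BIP}. It is an affine scheme $X=\Spec A^{\mathrm{gen}}$ of finite type over $\Rps$. It carries a representation $G_F\to\GL_n(A^{\mathrm{gen}})$ and an action of $\GL_n$ by conjugation, and it has the following properties.
\begin{itemize}
\item[(X1)] For a finite extension $\kappa$ of $k$ or of $L$, the points of $X$ with values in the $\cO$-algebra $\kappa$ are the continuous representations over $\kappa$ whose pseudorepresentation is a specialization of the universal one.
\item[(X2)] At such a point, with residue field $\kappa$, the completed local ring of $X$ is the framed deformation ring of the corresponding representation.
\item[(X3)] The ring of invariants $A^{\mathrm{gen}}[1/p]^{\GL_n}$ is $\Rps[1/p]$.
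\end{itemize}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\bar X\subset X$ be defined by $\varpi=\delta-1=0$. This scheme is $F$-finite, and its completed local ring at $\bar\rho$ is $R^\chi/\varpi$. Its strongly $F$-regular locus is open and invariant under conjugation. By Theorem \ref{semisimple} this locus contains the semisimplification of $\bar\rho$. The latter lies in the closure of the orbit of $\bar\rho$, so the locus contains $\bar\rho$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{splinter}]
Let $R$ be a complete local ring of dimension $r$, and suppose that $R/t$ is $F$-rational for a nonzerodivisor $t$. Ma and Schwede \cite[\S3]{MS} show that $R$ is pseudo-rational, and that $H^r_\fm(R)\to H^r_\fm(\mathcal B)$ is injective for every big Cohen--Macaulay $R$-algebra $\mathcal B$. By Theorem \ref{main} this applies to $R=R^\chi$ and $t=\varpi$.

A module-finite extension $R'$ of $R$ maps to a big Cohen--Macaulay $R$-algebra by \cite{An}. Hence $H^r_\fm(R)\to H^r_\fm(R')$ is injective. Since $R$ is Gorenstein, local duality shows that $\Hom_R(R',R)\to R$ is surjective. So $R\to R'$ splits.
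\end{proof}

\section{The Generic Fiber}

\subsection{Outline}
Now $p$ is arbitrary. We deduce Theorems \ref{generic} and \ref{pseudo} from the following statement about the scheme $X$ of Section \ref{global}.

\begin{thm}\label{Xrat}
The scheme $X[1/p]$ has rational singularities.
\end{thm}

There are no cycles in characteristic zero, so only part (a) of Theorem \ref{two} is needed.

\subsection{Rational singularities}
For excellent $\Q$-algebras, having rational singularities is an open condition. It is insensitive to completion, and it ascends along regular homomorphisms. We also use the following theorems. The first two are due to Elkik \cite{El} and Boutot \cite{Bt} for algebras of finite type over a field, and to Murayama \cite{Mu} in general.
\begin{itemize}
\item[(R1)] If $R$ is local and $R/t$ has rational singularities for a nonzerodivisor $t$ in the maximal ideal, then $R$ has rational singularities.
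\item[(R2)] A pure subring of a ring with rational singularities has rational singularities.
\item[(R3)] If a scheme of finite type over $\mathbb Z$ has $F$-rational fibers at almost all primes, then its fiber over $\Q$ has rational singularities (Smith \cite{Sm}).
\end{itemize}

\subsection{Proofs of the theorems}

\begin{proof}[Proof of Theorem \ref{Xrat}]
The scheme $X[1/p]$ is Jacobson, and the residue fields of its closed points are finite over $L$. The locus of points which are not rational singularities is closed and invariant under $\GL_n$. If it is nonempty, it contains a closed point together with the closure of its orbit. It then contains a semisimple representation $\rho$.

By (X2) it is thus enough to show that the ring $R=S/(f)$ of Section \ref{relations} has rational singularities. By (R2) we may enlarge $\kappa$, so that the constituents of $\rho$ are absolutely irreducible.

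Every orbit is a chain. By Proposition \ref{standard}, the restriction of $\Phi$ to $\bigoplus U_\Omega$ is given by the matrices $M_i$. These equations have integer coefficients. By Theorem \ref{two}(a) and Lemma \ref{degen}(2), they define a strongly $F$-regular complete intersection modulo every prime. By (R3), they define a complete intersection with rational singularities over $\kappa$.

This scheme is a linear section of the cone $\Phi=0$, of the expected dimension. So the coordinates of $\Phi$ form a regular sequence, and the cone has rational singularities by (R1). It also follows that the coordinate ring of the cone is $\mathrm{gr}_\fm R$.

Consider the extended Rees algebra $R[t,\fm t^{-1}]$. Its quotient by $t$ is $\mathrm{gr}_\fm R$. By (R1) it has rational singularities at its homogeneous maximal ideal. A further localization is $R[t]_{\fm R[t]}$, which is faithfully flat over $R$. By (R2), the ring $R$ has rational singularities.
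\end{proof}

\begin{proof}[Proof of Theorem \ref{generic}]
By (X2), the ring $R^\square$ is the completion of a local ring of the excellent scheme $X$. Hence $\Spec R^\square[1/p]\to X[1/p]$ is a regular morphism, and Theorem \ref{Xrat} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{pseudo}]
By (X3), the Reynolds operator makes $\Rps[1/p]$ a direct summand of $A^{\mathrm{gen}}[1/p]$. Apply Theorem \ref{Xrat} and (R2).
\end{proof}

\begin{thebibliography}{99}

\bibitem{AE} {\sc Aberbach, I., and Enescu, F.} The structure of $F$-pure rings. {\em Math. Z. 250} (2005).

\bibitem{AA} {\sc Aizenbud, A., and Avni, N.} Representation growth and rational singularities of the moduli space of local systems. {\em Invent. Math. 204} (2016).

\bibitem{An} {\sc Andr\'e, Y.} La conjecture du facteur direct. {\em Publ. Math. Inst. Hautes \'Etudes Sci. 127} (2018).

\bibitem{Bo} {\sc B\"ockle, G.} Demu\v{s}kin groups with group actions and applications to deformations of Galois representations. {\em Compositio Math. 121} (2000).

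\bibitem{BIP} {\sc B\"ockle, G., Iyengar, A., and Pa\v{s}k\=unas, V.} On local Galois deformation rings. {\em Forum Math. Pi 11} (2023).

\bibitem{Bt} {\sc Boutot, J.-F.} Singularit\'es rationnelles et quotients par les groupes r\'eductifs. {\em Invent. Math. 88} (1987).

\bibitem{Bu} {\sc Budur, N.} Rational singularities, quiver moment maps, and representations of surface groups. {\em Int. Math. Res. Not.} (2021).

\bibitem{Ch} {\sc Chenevier, G.} The $p$-adic analytic space of pseudocharacters of a profinite group and pseudorepresentations over arbitrary rings. In {\em Automorphic forms and Galois representations}, vol.~1. Cambridge University Press, 2014.

\bibitem{El} {\sc Elkik, R.} Singularit\'es rationnelles et d\'eformations. {\em Invent. Math. 47} (1978).

\bibitem{Fe} {\sc Fedder, R.} $F$-purity and rational singularity. {\em Trans. Amer. Math. Soc. 278} (1983).

\bibitem{Gl} {\sc Glassbrenner, D.} Strong $F$-regularity in images of regular rings. {\em Proc. Amer. Math. Soc. 124} (1996).

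\bibitem{Gy} {\sc Glynn, D.} The modular counterparts of Cayley's hyperdeterminants. {\em Bull. Austral. Math. Soc. 57} (1998).

\bibitem{HSS} {\sc Herbig, H.-C., Schwarz, G., and Seaton, C.} When does the zero fiber of the moment map have rational singularities? {\em Geom. Topol. 28} (2024).

\bibitem{HH1} {\sc Hochster, M., and Huneke, C.} Tight closure and strong $F$-regularity. {\em M\'em. Soc. Math. France 38} (1989).

\bibitem{HH2} {\sc Hochster, M., and Huneke, C.} $F$-regularity, test elements, and smooth base change. {\em Trans. Amer. Math. Soc. 346} (1994).

\bibitem{Kn} {\sc Knutson, A.} Frobenius splitting, point-counting, and degeneration. arXiv:0911.4941.

\bibitem{MS} {\sc Ma, L., and Schwede, K.} Singularities in mixed characteristic via perfectoid big Cohen--Macaulay algebras. {\em Duke Math. J. 170} (2021).

\bibitem{Ma} {\sc Mazur, B.} Deforming Galois representations. In {\em Galois groups over $\mathbb Q$}. Springer, 1989.

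\bibitem{Mu} {\sc Murayama, T.} Relative vanishing theorems for $\mathbf Q$-schemes. arXiv:2101.10397.

\bibitem{NSW} {\sc Neukirch, J., Schmidt, A., and Wingberg, K.} {\em Cohomology of number fields}, second ed. Springer, 2008.

\bibitem{PQ} {\sc Pa\v{s}k\=unas, V., and Quast, J.} On local Galois deformation rings: generalised reductive groups. arXiv:2404.14622.

\bibitem{Sm} {\sc Smith, K.} $F$-rational rings have rational singularities. {\em Amer. J. Math. 119} (1997).

\bibitem{Ve} {\sc Vernet, T.} Rational singularities for moment maps of totally negative quivers. arXiv:2209.14791.

\bibitem{WE} {\sc Wang-Erickson, C.} Algebraic families of Galois representations and moduli spaces. {\em Math. Ann. 371} (2018).

\end{thebibliography}

\end{document}
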